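\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}

\title{Frobenius map for toric degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For hypersurfaces and complete intersections in a torus, we determine the Frobenius matrix at the boundary point attached to an arbitrary regular triangulation. For the mirrors of smooth Calabi-Yau complete intersections in toric varieties the answer, in every dimension and at every prime, is the $p$-adic Gamma class.
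\end{abstract}

\maketitle

\section{Introduction}
The Frobenius map on the $p$-adic cohomology of a family is horizontal for the Gauss-Manin connection, so it can be recovered from its value at a single point. In mirror symmetry the natural point lies on the boundary of the moduli space. The value there is needed in the $p$-adic approach to instanton numbers \cite{ksv} and in the computation of zeta functions from Picard-Fuchs equations \cite{cos}. Shapiro \cite{sh1} found it for the mirror quintic and $p\neq2,5$. Its one off-diagonal entry is a series in the coefficients of the Dwork exponential, which he later identified with a rational multiple of $\zeta_p(3)$ \cite{sh2}. Candelas, de la Ossa and van Straten \cite{cos} conjectured the same shape for other Calabi-Yau threefolds, and Asakura and Hagihara \cite[Problem 1.1]{ah} asked for the matrix for general degenerations.

Several special families have been treated since. Kedlaya \cite{ked2} and Asakura and Hagihara \cite{ah} dealt with hypergeometric equations in one variable. Beukers and Vlasenko \cite{bv} dealt with two Calabi-Yau pencils in the $n$-dimensional torus: the simplicial one for $p>n+1$, and the hyperoctahedral one for $p>n$ under an irreducibility assumption. Bai, Pomerleano and Seidel \cite{bps} showed that the $p$-adic Gamma class is the constant term of an overconvergent Frobenius structure on the quantum connection of a toric Fano manifold. Bai, Lee and Pomerleano \cite{blp} used the same class to put a Frobenius structure on the $A$-model of a Calabi-Yau threefold.

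Here we compute the matrix for every Newton polytope and every regular triangulation of it. Let $Z$ be the hypersurface $\sum_i\epsilon_i\lambda^{w_i}x^{v_i}=0$ in the $n$-dimensional torus, where the $\epsilon_i$ are Teichm\"uller units and the weights $w_i$ induce a triangulation.\footnote{This holds for $w$ outside finitely many hyperplanes. Some such condition is needed for a closed formula, since $w=0$ gives an arbitrary constant family.} The triangulation defines a toric orbifold with divisor classes $D_i$. Its orbifold cohomology is a sum of graded rings $Q_\alpha$, indexed by certain rational vectors $\alpha$ with entries in $[0,1)$. Suppose first that $p$ does not divide the volume of any maximal simplex. We prove that the Frobenius map on the whole primitive cohomology of $Z$ is given at $\lambda=0$ by
\begin{equation}\label{intro}
Q_\alpha\to Q_{\alpha'},\qquad h\mapsto \frac{(-1)^{|\alpha|}\,p^{\,n-|\alpha|-j}}{\prod_i\Gamma_p(\alpha_i'-D_i)}\,h
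\end{equation}
(Theorem \ref{main} and Corollary \ref{hyp}). In this formula $j$ is the degree of $h$, $|\alpha|=\sum\alpha_i$, the vector $\alpha'$ is the fractional part of $p\alpha$, and $\Gamma_p$ is Morita's Gamma function. The hypersurface need not be Calabi-Yau and the limit need not be of Tate type. Complete intersections are included through their Dwork cohomology.

The remaining primes are covered as well. For any $p$, the sectors $\alpha$ with denominators prime to $p$ form a quotient of the cohomology on which the same formula holds. They account for all the periods of the universal family that are tame at the boundary point (Theorem \ref{all}). As a result, if $Z$ is the Batyrev-Borisov mirror of a smooth Calabi-Yau complete intersection $X$, then \emph{at every prime} the limiting Frobenius map on the part mirror to the ambient cohomology of $X$ is
$$h\mapsto p^{\dim X-j}\exp\Big(-\sum_{k=3,5,\dots}(k-1)!\,\zeta_p^*(k)\,\mathrm{ch}_k(X)\Big)h$$
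(Theorem \ref{cy}). Here $\zeta^*_p(k)=(1-p^{-k})\zeta_p(k)$ is the Kubota-Leopoldt value $L_p(k,\omega^{1-k})$. For threefolds this is the shape predicted in \cite{cos}, with off-diagonal entry $-p^3\chi(X)\zeta_p^*(3)$. We do not prove that $\zeta_p^*(3)\neq0$ for all $p$.

In place of the reduction of $Fr(\omega)$ to a basis, which is the method of \cite{sh1}, we compute its periods. These are the $\Gamma$-series of Gelfand, Kapranov and Zelevinsky \cite{gkz}, in the cohomology valued form due to Borisov and Horja \cite{bh,horja}, and the action of Frobenius on them comes from an identity in one variable. This mechanism goes back to Dwork \cite{boy}. Adolphson and Sperber \cite{as2} used it to obtain an eigenvector property of $A$-hypergeometric series. We apply it with nilpotent exponents, so as to reach a full set of solutions, and we prove the estimates that identify the outcome with the Frobenius matrix. For complex analogues of our results see \cite{iri,am}.

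\section{Preliminaries}
Let $p$ be any prime, $\F$ a finite field of characteristic $p$, and $K=W(\F)[1/p](\pi)$ with $\pi^{p-1}=-p$. Let $\sigma$ be the Frobenius automorphism of $K$ that fixes $\pi$. Put
$$A(y)=e^{\pi(y^p-y)}=\sum A_jy^j.$$
Dwork's estimate is $\ord_pA_j\geq j(p-1)/p^2$. The function $\Gamma_p$ is locally analytic on $\Z_p$. It satisfies $\Gamma_p(0)=1$, and $\Gamma_p(s+1)/\Gamma_p(s)$ equals $-s$ for units $s$ and $-1$ otherwise. Near $0$ we have \cite[Prop. 11.5.19]{cohen}
\begin{equation}\label{loggamma}
\log\Gamma_p(s)=\Gamma_p'(0)s-\sum_{k=3,5,\dots}\frac{\zeta_p^*(k)}{k}s^k.
\end{equation}
For nilpotent $D$ we define $\Gamma_p(s+D)$ by Taylor's formula. We write $[s]_n=s(s-1)\cdots(s-n+1)$. For a vector $k$ we write $|k|$ for the sum of its entries and $\|k\|$ for the sum of their real absolute values.

Let $M\cong\Z^d$ be a lattice with a homomorphism $\deg:M\to\Z$. Fix distinct elements $a_1,\dots,a_N$ of degree $1$ that span $M_{\mathbb R}$. They generate a cone $C$ with interior $C^\circ$. Fix also $w\in\Z^N$.

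\begin{definition}
Let $T$ be the collection of subsets $I\subset\{1,\dots,N\}$ for which some linear form $m$ on $M_{\mathbb R}$ satisfies $m(a_i)\leq w_i$ for all $i$, with equality for $i\in I$. We assume throughout that $T$ is a triangulation, i.e., that $\{a_i\}_{i\in I}$ is linearly independent for each $I\in T$. We call $I$ \emph{interior} if no facet of $C$ contains $\{a_i\}_{i\in I}$.
\end{definition}

By linear programming duality, each $u\in C$ is uniquely of the form $\sum q_ia_i$ with $q\geq0$ and $\supp q\in T$. This vector $q=q(u)$ is the unique minimizer of $w\cdot q$ among all $q\geq0$ with $\sum q_ia_i=u$. A maximal $I\in T$ has $d$ elements, and its linear form $m_I$ satisfies $m_I(a_i)<w_i$ for $i\notin I$. For such $I$ let $\vol(I)$ be the index of $\sum_{i\in I}\Z a_i$ in $M$, and put $\Vol=\sum_I\vol(I)$.

\begin{definition}
A \emph{sector} is a vector $\alpha\in[0,1)^N$ with $\supp\alpha\in T$ and $\sum\alpha_ia_i\in M$. It is \emph{tame} if $\alpha\in\Z_{(p)}^N$. Write $D_I=\prod_{i\in I}D_i$. Let $Q_\alpha$ be the quotient of $\Q[D_1,\dots,D_N]$ by the relations
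\begin{align*}
\textstyle\sum_im(a_i)D_i&=0&&\text{for } m\in\mathrm{Hom}(M,\Z),\\
D_I&=0&&\text{for } I\cap\supp\alpha=\emptyset,\quad I\cup\supp\alpha\notin T.
\end{align*}
Let $Q_\alpha^\circ$ be the ideal generated by the $D_I$ for which $I\cap\supp\alpha=\emptyset$ and $I\cup\supp\alpha$ is an interior member of $T$. Put $Q=\bigoplus Q_\alpha$ and $Q^\circ=\bigoplus Q^\circ_\alpha$, and let $Q^t$ be the sum of the $Q_\alpha$ over the tame sectors.
\end{definition}

Note that $|\alpha|=\deg\sum\alpha_ia_i$ is an integer.

\begin{lemma}\label{dim}
We have $\dim Q=\Vol$, and the $D_i$ are nilpotent in each $Q_\alpha$. Moreover $Q^t=Q$ if and only if $p$ divides none of the $\vol(I)$.
\end{lemma}
\begin{proof}
The monomial relations define the face ring of the star of $\supp\alpha$. The star is a ball, so this ring is Cohen-Macaulay. The linear forms are a system of parameters because each simplex is linearly independent. Hence the dimension of the graded ring $Q_\alpha$ is the number of maximal $I$ containing $\supp\alpha$ \cite[Ch. II, III]{stanley}. The sectors supported in a maximal $I$ correspond bijectively to the elements of $M/\sum_{i\in I}\Z a_i$, and the tame ones to the elements of order prime to $p$.
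\end{proof}

\section{General structures}

\subsection{The family}
We study
$$F=\sum_iz_ix^{a_i},\qquad z_i=\epsilon_i\lambda^{w_i},$$
where the $\epsilon_i$ are roots of unity of order prime to $p$. A hypersurface $f=0$ corresponds to $F=tf$, and a complete intersection to $F=\sum t_jf_j$; see Section \ref{geom}. After replacing $\lambda$ by a power, we assume that $w\cdot\alpha\in\Z$ for all sectors. After enlarging $\F$, we extend the character $\ell\mapsto\epsilon^\ell$ to the group generated by $\Z^N$ and the sectors, still with values of order prime to $p$. On this group $z^\ell=\epsilon^\ell\lambda^{w\cdot\ell}$ makes sense. We set $\sigma(\lambda)=\lambda^p$, so that $\sigma(z^\ell)=z^{p\ell}$.

\subsection{Dwork cohomology}
For a Laurent series $g=\sum g_\nu\lambda^\nu$ over $K$ put $|g|_\rho=\sup|g_\nu|\rho^\nu$. For $\rho<1$ let $\cE_\rho$ be the Banach algebra of series with $\|g\|_\rho=\max(|g|_\rho,|g|_1)<\infty$. The union $\cE^\dagger$ of the $\cE_\rho$ is a field containing $K(\lambda)$. It lies in the Robba ring $\cR$ of series converging on some annulus $\rho\leq|\lambda|<1$. Its completion for $|\cdot|_1$ is a field $\cE$ with residue field $\F((\lambda))$.

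Let $\cA_\rho$ be the Banach algebra of series $\sum_{u\in M}g_ux^u$ with $\|g_u\|_\rho\,\rho^{-\|u\|}\to0$, and let $\cA=\bigcup_{\rho<1}\cA_\rho$. For $m\in\mathrm{Hom}(M,\Z)$ the twisted derivative is
$$\partial_mx^u=m(u)x^u+\pi\sum_im(a_i)z_ix^{u+a_i}.$$
Elements of $\sum_m\partial_m\cA$ are called exact.

\begin{definition}
Let $H$ be the quotient of $\cA$ by those elements that are, in some $\cA_\rho$, limits of exact elements. Let $H^\circ\subset H$ be the image of the series supported in $C^\circ$. Let $H_{alg}$ and $H_{rig}$ be the quotients of $K(\lambda)[M]$ and of the weak completion $\cE[M]^\dagger$, respectively, by the images of the $\partial_m$.
\end{definition}

Thus $H_{rig}$ is the top rigid cohomology of the torus over $\F((\lambda))$ with coefficients in the Dwork isocrystal of $F$. The rigid cohomology of an overconvergent $F$-isocrystal on a smooth variety is finite dimensional \cite{ked1}. By the open mapping theorem the exact forms on a smooth affine variety are therefore closed, and so $H$ maps to $H_{rig}$. Every relation that we prove in $H$ is then a relation in rigid cohomology.

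\subsection{The Frobenius map and the connection}
Extend $\sigma$ to $\cA$ by $x^u\mapsto x^{pu}$. Viewing $g$ as the form $g\,e^{\pi F}dx/x$ leads to the operators
$$Fr(g)=p^d\prod_iA(z_ix^{a_i})\,\sigma(g),\qquad \delta=\lambda\partial_\lambda+\pi\sum_iw_iz_ix^{a_i}.$$
They satisfy $\partial_mFr=pFr\,\partial_m$, $\delta\,\partial_m=\partial_m\delta$ and $\delta Fr=pFr\,\delta$. Each of them maps every $\cA_\rho$ continuously to some $\cA_{\rho'}$ and preserves support in $C^\circ$. So they act on $H$ and $H^\circ$, compatibly with their action on $H_{rig}$.

\section{The classes $\omega_u$ and their reduction}
We begin with the algebraic cohomology. The reduction below is of the usual kind (compare \cite{as1}), but we need to keep track of the complexity of its coefficients. The \emph{height} of a rational function is the larger of the degrees of its numerator and denominator.

\begin{definition}
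For $u\in M\cap C$ let $\omega_u=\pi^{\deg u}z^{q(u)}x^u$.
\end{definition}

\begin{lemma}\label{reduce}
There is a set $\cB_0\subset M\cap C$ of $\Vol$ elements such that in $H_{alg}$ every $x^u$, $u\in M$, is a combination of the $\omega_b$, $b\in\cB_0$, with coefficients of height $O(1+\|u\|)$. If $\deg u>0$, the combination does not involve $\omega_0=1$, and it is obtained using only the relations $\partial_mx^v$ with $\deg v>0$ or $v=0$.
\end{lemma}
\begin{proof}
Let $V=K[\lambda]_{(\lambda)}$ and $S=\bigoplus V\omega_u$, graded by $\deg$. Put $Y_i=\pi z_ix^{a_i}$. By the minimizing property of $q$, the product $Y_i\omega_u$ equals $\omega_{u+a_i}$ if $\{i\}\cup\supp q(u)\in T$, and lies in $\lambda S$ otherwise. Write $q(u)=\alpha+n$ with $\alpha$ a sector and $n\in\Z_{\geq0}^N$, and put $F_m=\sum m(a_i)Y_i$. Then $\omega_u\mapsto D^n\in Q_\alpha$ identifies $S/(\lambda S+\sum F_mS)$ with $K\otimes Q$. Choose $\cB_0$ so that these monomials form a basis. By Nakayama's lemma,
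\begin{equation}\label{nak}
S_e=\sum_{b\in\cB_0,\ \deg b=e}V\omega_b+\sum_mF_mS_{e-1}.
\end{equation}
In $H_{alg}$ we have $F_mx^v=-m(v)x^v$. Induction on the degree therefore reduces every $x^u$ with $u\in C$.

Let $e_0$ be the largest degree occurring in $\cB_0$. The semigroup $M\cap C$ is finitely generated. So each of its elements of degree $>e_0$ is $v+u'$, where $u'\in M\cap C$ and $v$ belongs to a fixed finite set of elements of degree $>e_0$. Apply \eqref{nak} to $x^v$ and multiply by $x^{u'}$. This lowers the degree by one, using coefficients from a fixed finite dimensional $K$-subspace of $K(\lambda)$.

If $u\notin C$, then $m(u)<0$ for the primitive inward normal $m$ of some facet, and
$$x^u=-\frac{\pi}{m(u)}\sum_im(a_i)z_ix^{u+a_i}$$
in $H_{alg}$. Each term that occurs has a smaller value of $\sum\max(0,-m'(u))$, the sum being over all facet normals $m'$. So we reach $C$ in $O(\|u\|)$ steps, each of which raises the degree by one.

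In all there are $O(1+\|u\|)$ steps, with coefficients in one finite dimensional space. This gives the height bound. The last assertion is visible from the steps, since $m(0)=0$.
\end{proof}

\section{The coefficients $c(\ell)$ and the fiber at $\lambda=0$}
In this section we write down the periods of the $x^u$. We use them to identify the fiber at $\lambda=0$ with $Q$ and to control the reduction $p$-adically.

\begin{definition}
For $k\in\Z$ let $c_k(s)=\Gamma(1+s)/\Gamma(1+s+k)$. Thus $c_k(s)=1/[s+k]_k$ for $k\geq0$ and $c_k(s)=[s]_{-k}$ for $k\leq0$, and
\begin{equation}\label{rec}
(s+k)c_k(s)=c_{k-1}(s).
\end{equation}
For a sector $\alpha$ and $\ell=k-\alpha$ with $k\in\Z^N$ put
$$c(\ell)=\prod_ic_{k_i}(D_i-\alpha_i)\in Q_\alpha,\qquad u(\ell)=-\sum_i\ell_ia_i\in M.$$
For $u\in M\cap C$ put $[u]=c(-q(u))\in Q$.
\end{definition}

\begin{lemma}\label{support}
There are constants $\kappa,\kappa'>0$ such that the following hold whenever $c(\ell)\neq0$ and $u=u(\ell)$.
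\begin{enumerate}
\item $w\cdot\ell\geq\kappa\|\ell\|-\kappa'\|u\|$.
\item If $u\in C$, then $w\cdot(\ell+q(u))\geq0$, with equality only for $\ell=-q(u)$.
\item If $u\in C^\circ$, then $c(\ell)\in Q^\circ$.
\end{enumerate}
The classes $[u]$ span $Q$, and those with $u\in C^\circ$ span $Q^\circ$.
\end{lemma}
\begin{proof}
Let $J=\{i:\ell_i\notin\Z_{\geq0}\}$. It contains $\supp\alpha$, and $c(\ell)$ is divisible by $D_{J\setminus\supp\alpha}$. Hence $J\in T$. Choose a maximal $I\supset J$. Then
$$w\cdot\ell+m_I(u)=\sum_{i\notin I}\ell_i\,(w_i-m_I(a_i)),$$
where $\ell_i\geq0$ and $w_i-m_I(a_i)>0$ in each term. The $\ell_i$ with $i\in I$ are linear functions of $u$ and the other $\ell_i$. This gives (1).

We also have $m_I(u)\leq w\cdot q(u)$, with equality only if $\supp q(u)\subset I$. This gives the inequality in (2). Equality forces both $\ell$ and $q(u)$ to be supported in $I$, and then $\ell=-q(u)$.

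If $J$ lies in a facet with inward normal $m$, then $m(u)=-\sum_{i\notin J}\ell_im(a_i)\leq0$. This gives (3).

Finally, for $q(u)=\alpha+n$ we have $[u]=\prod[D_i-\alpha_i]_{n_i}$. As $n$ runs over $\Z_{\geq0}^N$ these products form a basis of the polynomial ring, and they vanish in $Q_\alpha$ unless $\supp(\alpha+n)\in T$. If $I$ is disjoint from $\supp\alpha$, those with $n_i\geq1$ for all $i\in I$ span the multiples of $D_I$.
\end{proof}

\subsection{The period map}
\begin{definition}
For $u\in M$ and a sector $\alpha$ let
$$P_\alpha(x^u)=\pi^{-\deg u}\sum_{\ell\in\Z^N-\alpha,\ u(\ell)=u}c(\ell)z^\ell\ \in K((\lambda))\otimes Q_\alpha.$$
Let $\widehat P$ be the sum of all the $P_\alpha$, and $P$ the sum over the tame sectors. Put $\cN=\sum w_iD_i$.
\end{definition}

The series makes sense by Lemma \ref{support}(1).

\begin{lemma}\label{formal}
The map $\widehat P$ induces an isomorphism $K((\lambda))\otimes H_{alg}\to K((\lambda))\otimes Q$ that takes $\delta$ to $\lambda\partial_\lambda+\cN$. It satisfies $\widehat P(\omega_u)=[u]+O(\lambda)$.
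\end{lemma}
\begin{proof}
By \eqref{rec}, the series $\pi z_iP_\alpha(x^{u+a_i})$ is obtained from $P_\alpha(x^u)$ by multiplying the term of index $\ell$ by $\ell_i+D_i$. Since $\sum m(a_i)(\ell_i+D_i)=-m(u)$, the map kills $\partial_mx^u$. Since $\sum w_i(\ell_i+D_i)=w\cdot\ell+\cN$, it is horizontal. The leading term comes from Lemma \ref{support}(2). The $[u]$ span $Q$, so the map is surjective. It is bijective by Lemmas \ref{dim} and \ref{reduce}.
\end{proof}

Thus the $K[[\lambda]]$-span of the $\omega_u$ is the extension of the cohomology to $\lambda=0$ on which $\delta$ has nilpotent residue. We identify its fiber with $K\otimes Q$ by $\omega_u\mapsto[u]$. The residue is then $\cN$.

\subsection{Convergence}
We give $K[D]/(D^e)$ the norm equal to the maximum of the coefficients.

\begin{lemma}\label{growth}
Let $\alpha\in\Z_{(p)}\cap[0,1)$. In $K[D]/(D^e)$ the element $\pi^kc_k(D-\alpha)$ equals $D\varepsilon_k$ if $\alpha=0$ and $k<0$, and equals $\varepsilon_k$ otherwise, where $\varepsilon_k$ is a unit and the norms of $\varepsilon_k^{\pm1}$ grow at most polynomially in $k$.
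\end{lemma}
\begin{proof}
Up to a factor $\pi$, either $\varepsilon_k$ or its inverse is $\pi^{-\nu}\prod(t+D)$, where $t$ runs over $\nu\leq\|k\|$ consecutive non-zero elements of $\Z-\alpha$ of real size at most $\|k\|+1$. Each has $\ord_pt\leq L$, where $L=O(\log(2+\|k\|))$. The number of $t$ divisible by $p^i$ differs from $\nu/p^i$ by at most $1$. Hence $\ord_p\prod t=\nu/(p-1)+O(\log(2+\|k\|))$. The coefficient of $D^i$ in $\prod(1+D/t)^{\pm1}$ has norm at most $p^{iL}$, and $i<e$.
\end{proof}

For $\ell=k-\alpha$ we have $-\deg u(\ell)=|k|-|\alpha|$. So for tame $\alpha$ the coefficients $\pi^{-\deg u(\ell)}c(\ell)$ grow at most polynomially in $\ell$. By Lemma \ref{support}(1), the series $P(x^u)$ converges for $0<|\lambda|<1$, and
\begin{equation}\label{bound}
|P(x^u)|_\eta\leq C_\eta\,\eta^{-\kappa'\|u\|}\qquad(0<\eta<1)
\end{equation}
with $C_\eta$ independent of $u$. Therefore $P$ extends continuously to each $\cA_\rho$, and it induces a horizontal $\cE^\dagger$-linear map
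$$P:H\to\cR\otimes Q^t.$$

From now on $(M^\bullet,Q^\bullet,H^\bullet)$ stands for either $(M,Q,H)$ or $(M\cap C^\circ,Q^\circ,H^\circ)$. Choose $\cB\subset M^\bullet\cap C$ so that the $[b]$, $b\in\cB$, form a basis of $Q^\bullet$. By Lemma \ref{support}(3), $\widehat P(\omega_b)$ has coefficients in $K\otimes Q^\bullet$. Let $\Pi$ be the matrix with columns $\widehat P(\omega_b)$, written in the basis $[b]$. Then $\Pi(0)=1$.

\begin{theorem}\label{basis}
Suppose that $Q^\bullet\subset Q^t$. Then $\Pi$ is analytic for $|\lambda|<1$ and invertible over $\cR$, and the $\omega_b$, $b\in\cB$, form a basis of $H^\bullet$. If $Q=Q^t$, then $\cE\otimes H=H_{rig}$.
\end{theorem}
\begin{proof}
Let $W\subset H_{alg}$ be the span of the $x^u$ with $u\in M^\bullet$. It is stable under $\delta$, and by Lemmas \ref{support}(3) and \ref{formal} the $\omega_b$ form a basis of it. Hence $\lambda\Pi'+\cN\Pi=\Pi G$ for a matrix $G$ of rational functions. The matrix $\Pi$ is analytic by \eqref{bound}. Its determinant is a non-zero solution of a first order equation, so it has no zeros on an annulus $\eta_0\leq|\lambda|<1$ that avoids the poles of $G$. Thus $\Pi$ is invertible over $\cR$, and the $\omega_b$ are independent in $H$.

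For $u\in M^\bullet$ let $R_u$ be the vector of coordinates of $x^u$ in this basis of $W$. Then $R_u=\Pi^{-1}P(x^u)$. So $R_u$ has no poles on the annulus and obeys a bound of the form \eqref{bound} for $\eta_0\leq\eta<1$. A rational function $R$ of height $n$ satisfies $|R|_1\leq\eta^{-n}|R|_\eta$. By Lemma \ref{reduce} there is therefore a constant $\kappa''$, independent of $\eta$, with
\begin{equation}\label{Rbound}
\|R_u\|_\eta\leq C'_\eta\,\eta^{-\kappa''\|u\|}\qquad(\eta_0\leq\eta<1).
\end{equation}
Let $g=\sum g_ux^u\in\cA_\rho$ be supported in $M^\bullet$. For $\eta$ close to $1$ the sum $\sum g_uR_u$ converges in $\cE_\eta^{\cB}$ to a vector $(f_b)$. Truncating $g$ exhibits $g-\sum f_b\omega_b$ as a limit in $\cA_\eta$ of exact elements. So the $\omega_b$ span $H^\bullet$.

Suppose $Q=Q^t$, and take $M^\bullet=M$. By \eqref{Rbound}, $|R_u|_1$ grows subexponentially. Hence $g\mapsto\sum g_uR_u$ is defined on $\cE[M]^\dagger$, and it kills the images of the $\partial_m$. So the $\omega_b$ are independent in $H_{rig}$. They span it by the same truncation argument.
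\end{proof}

\section{Calculation of the Frobenius matrix}

\subsection{One variable}
The following lemma says that the two-sided solution $\sum_k\pi^kc_k(s)y^{s+k}$ of the equation $E'=\pi E$ transforms under Frobenius as $e^{\pi y}$ does, up to a Gamma factor. For $D=0$ it is essentially Dwork's computation in \cite{boy}.

\begin{lemma}\label{key}
Let $\alpha\in\Z_{(p)}\cap[0,1)$, and write $p\alpha=\tau+\alpha'$ with $\tau\in\Z$ and $\alpha'\in[0,1)$. For $n\in\Z$ we have in $K[D]/(D^e)$
$$\sum_{j\geq0}A_j\pi^{-j}c_{n-j}(D-\alpha')=
\begin{cases}
\dfrac{(-p)^{-k}\,c_k(D/p-\alpha)}{\Gamma_p(\alpha'-D)}& n=pk-\tau,\\[2mm]
0& n\not\equiv-\tau \bmod p.
\end{cases}$$
\end{lemma}
\begin{proof}
Put $s=D-\alpha'$ and let $\theta_n$ be $\pi^n$ times the left side. By Lemma \ref{growth} the sum converges and $\theta_n$ grows at most polynomially. From \eqref{rec} and $jA_j=p\pi A_{j-p}-\pi A_{j-1}$ we get
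$$(s+n)\theta_n=p\pi\,\theta_{n-p}.$$
If $n\not\equiv-\tau$, then $s+n$ is a unit of $\Z_p[D]/(D^e)$. Hence $\|\theta_n\|=|p\pi|^\nu\|\theta_{n-p\nu}\|$ for all $\nu\geq0$, which forces $\theta_n=0$.

If $n=pk-\tau$, the relation reads $(D/p-\alpha+k)\theta_n=\pi\theta_{n-p}$. The first factor is invertible for $k\geq1$. Comparing with \eqref{rec} gives
$$\theta_{pk-\tau}=\pi^kc_k(D/p-\alpha)\,\theta_{-\tau}.$$
Now $\theta_{-\tau}=\pi^{-\tau}g(s)$, where $g(t)=\sum_jA_j\pi^{-j}[t]_{\tau+j}$. As $\pi^{k-pk}=(-p)^{-k}$, it remains to show that $g(t)=1/\Gamma_p(-t)$ near $t=-\alpha'$.

On the disc $|t+\alpha'|\leq p^{-\nu}$ in $\mathbb C_p$ we have $\ord_p[t]_j\geq\sum_{i=1}^\nu\lfloor j/p^i\rfloor$. By Dwork's estimate, $g$ converges uniformly on this disc when $\nu$ is large. Next, $\sum A_j\pi^{-j}y^j=\exp(-y-y^p/p)$. So at a non-negative integer $t=p\mu+\tau$ the value $g(t)$ is $t!$ times the coefficient of $y^{p\mu}$ in $\exp(-y^p/p)$. That is,
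$$g(t)=\frac{(-1)^\mu\,t!}{p^\mu\mu!}=\frac1{\Gamma_p(-t)},$$
the second equality being the functional equation of $\Gamma_p$ applied $t$ times. Such integers accumulate at $-\alpha'=\tau-p\alpha$, so the two analytic functions agree near that point.
\end{proof}

\subsection{The matrix at $\lambda=0$}
For a tame sector $\alpha$ let $\alpha'$ be the fractional part of $p\alpha$. The map $\alpha\mapsto\alpha'$ permutes the tame sectors and preserves supports. In particular the rings $Q_\alpha$ and $Q_{\alpha'}$ have the same presentation.

\begin{definition}
Let $\Phi$ be the automorphism of $\Q_p\otimes Q^t$ that sends $h(D)\in Q_\alpha$ to
$$\Phi(h)=\frac{p^d\,(-p)^{-|\alpha|}}{\prod_i\Gamma_p(\alpha'_i-D_i)}\;h(D/p)\ \in\Q_p\otimes Q_{\alpha'}.$$
\end{definition}

\begin{theorem}\label{main}
Let $p$ be any prime.
\begin{enumerate}
\item The map $P:\cR\otimes H\to\cR\otimes Q^t$ is surjective, and
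$$P\circ Fr=(\sigma\otimes\Phi)\circ P.$$
\item Suppose that $Q^\bullet\subset Q^t$; this holds whenever $p$ divides none of the $\vol(I)$. Then the matrix of $Fr$ on $H^\bullet$ in the basis $\omega_b$ is
$$\Pi^{-1}\,\Phi\,\sigma(\Pi).$$
It is meromorphic on the open unit disc and regular at $\lambda=0$, and its value there is the matrix of $\Phi$ in the basis $[b]$.
\end{enumerate}
\end{theorem}
\begin{proof}
By semilinearity and continuity it suffices to prove the identity in (1) on $x^u$. Write $A_j=\prod A_{j_i}$ for $j\in\Z^N_{\geq0}$, so that $Fr(x^u)=p^d\sum_jA_jz^jx^{pu+\sum j_ia_i}$. Applying $P_{\alpha'}$ gives a double series. Its terms tend to zero in the norm $|\cdot|_\eta$ for $\eta$ close to $1$, by Dwork's estimate and Lemmas \ref{support}(1) and \ref{growth}. We may therefore collect the terms according to the total exponent $\ell'=n-\alpha'$ of $z$:
$$P_{\alpha'}(Fr\,x^u)=p^d\pi^{-p\deg u}\sum_{u(\ell')=pu}z^{\ell'}\prod_i\Big(\sum_{j\geq0}A_j\pi^{-j}c_{n_i-j}(D_i-\alpha_i')\Big).$$
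By Lemma \ref{key}, only the exponents $\ell'=p\ell$ with $\ell=k-\alpha$, $k\in\Z^N$, contribute. For these $u(\ell)=u$ and $|k|=|\alpha|-\deg u$, so that
$$\pi^{-p\deg u}(-p)^{-|k|}=\pi^{-\deg u}(-p)^{-|\alpha|}.$$
The sum is thus $\pi^{-\deg u}\sum_\ell\Phi(c(\ell))z^{p\ell}=(\sigma\otimes\Phi)P_\alpha(x^u)$.

For surjectivity consider the matrix with columns $P(\omega_b)$, where the $[b]$ form a basis of $Q$. It is analytic on the disc and has rank $\dim Q^t$ at $0$. As in the proof of Theorem \ref{basis}, the vector of its maximal minors satisfies a linear differential system with rational coefficients. So the minors have no common zero on some annulus $\eta_0\leq|\lambda|<1$. They generate the unit ideal, since finitely generated ideals of $\cR$ are principal \cite{laz}.

In the situation of (2), Theorem \ref{basis} shows that $Fr$ has a matrix $\mathbf F$ over $\cE^\dagger$. By (1), $\Pi\,\mathbf F=\Phi\,\sigma(\Pi)$. Since $\Pi(0)=1$, this proves (2).
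\end{proof}

If every $\vol(I)$ equals $1$, the only sector is $\alpha=0$ and part (2) applies to all of $H$ at every prime. Taking $m=\deg$ shows that $\sum D_i=0$. So by \eqref{loggamma},
$$\Phi(h)=p^{d}\exp\Big(-\sum_{k=3,5,\dots}\frac{\zeta_p^*(k)}{k}\sum_iD_i^k\Big)h(D/p).$$

\subsection{The universal family}
We now show that nothing tame is lost by passing from $Q$ to $Q^t$. In this subsection the $z_i$ are independent variables, $\sigma(z_i)=z_i^p$, and $w$ specifies the direction of approach to the boundary. Let $\cR_w$ be the ring of Laurent series in $z$ that converge on the tori $|z_i|=\eta^{w_i}$ for all $\eta<1$ close to $1$.

\begin{definition}
A \emph{tame period} is a $K[z^{\pm1}]$-linear map
$$\Psi:K[z^{\pm1}][M]\to\bigoplus_{\alpha\in(\Z_{(p)}\cap[0,1))^N}z^{-\alpha}\,\cR_w[\log z_1,\dots,\log z_N]$$
that kills the images of the $\partial_m$ and is horizontal, i.e., $\partial_{z_i}\Psi(x^u)=\pi\Psi(x^{u+a_i})$.
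\end{definition}

Put $z^D=\exp(\sum D_i\log z_i)$. For a linear form $\xi$ on $K\otimes Q^t$ let $\Psi_\xi=\xi(z^DP)$.

\begin{theorem}\label{all}
For every prime $p$, the map $\xi\mapsto\Psi_\xi$ is an isomorphism from the dual of $K\otimes Q^t$ to the space of tame periods. Each $\Psi_\xi$ extends to series overconvergent in $z^{\pm1}$ and $x^{\pm1}$, and
$$\Psi_\xi(Fr\,x^u)(z)=\Psi_{\xi\circ\Phi}(x^u)(z^p).$$
In particular there are $\Vol$ independent tame periods if and only if $p$ divides none of the $\vol(I)$.
\end{theorem}
\begin{proof}
The horizontality of $P$, the estimate \eqref{bound} and the identity of Theorem \ref{main}(1) were proved separately for each exponent $\ell$. They remain valid for independent $z_i$. Together with $z^D\Phi=\Phi z^{pD}$, they show that $\Psi_\xi$ is a tame period with the stated properties. We must prove that each tame period $\Psi$ comes from exactly one $\xi$.

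Write $\Psi(x^u)=\sum_\ell z^\ell\phi_{u,\ell}$, where the $\phi_{u,\ell}$ are polynomials in the $\log z_i$. Let $D_i$ act on them as $\partial/\partial\log z_i$. The two conditions on $\Psi$ imply that $\phi_{u,\ell}$ is killed by $m(u-u(\ell))+\sum m(a_i)D_i$ for all $m$. The $D_i$ are locally nilpotent, so $\phi_{u,\ell}=0$ unless $u=u(\ell)$. The remaining polynomials $\phi_\ell=\phi_{u(\ell),\ell}$ are killed by the $\sum m(a_i)D_i$. Horizontality says that $(\ell_i+D_i)\phi_\ell=\pi\phi_{\ell-e_i}$, where $e_i$ is the $i$th unit vector. By \eqref{rec},
\begin{equation}\label{phi}
\phi_{k-\alpha}=\prod_i\pi^{k_i}c_{k_i}(D_i-\alpha_i)\ \phi_{-\alpha}.
\end{equation}

Let $I$ be disjoint from $\supp\alpha$, possibly empty, with $J=I\cup\supp\alpha\notin T$. We claim that $D_I\phi_{-\alpha}=0$. Let $k$ be an integral vector that is a positive multiple of $q(\sum_{J}a_i)-\sum_Je_i$. Then $\sum k_ia_i=0$, $w\cdot k<0$, and $k_i\geq0$ for $i\notin J$. For $\nu\geq1$, Lemma \ref{growth} and \eqref{phi} give $\phi_{\nu k-\alpha}=\varepsilon_\nu D_{I'}\phi_{-\alpha}$. Here $I'=\{i\in I:k_i<0\}$, and the operators $\varepsilon_\nu^{-1}$ grow at most polynomially. If $D_I\phi_{-\alpha}\neq0$, the norms of the $\phi_{\nu k-\alpha}$ thus decay at most polynomially. They all occur in the single series $\Psi(x^{u(-\alpha)})$, while $|z^{\nu k}|=\eta^{\nu w\cdot k}$ grows exponentially. This contradicts convergence and proves the claim.

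So $\phi_{-\alpha}=0$ unless $\alpha$ is a sector, and then $\xi_\alpha(h)=\pi^{|\alpha|}(h(D)\phi_{-\alpha})(0)$ is a well defined linear form on $Q_\alpha$. It is the only one with $\phi_{-\alpha}=\pi^{-|\alpha|}\xi_\alpha(z^D)$. By \eqref{phi}, $\Psi=\Psi_\xi$ for $\xi=(\xi_\alpha)$.
\end{proof}

\subsection{Hypersurfaces and complete intersections}\label{geom}
We return to $z_i=\epsilon_i\lambda^{w_i}$. Let $M=\Z^r\oplus\Z^n$ and $F=\sum_{j=1}^rt_jf_j(x_1,\dots,x_n)$, with $\deg$ the total degree in $t$. In the torus $\mathbb T=\mathbb G_m^n$ over $\F((\lambda))$ let $Z$ be given by $f_1=\dots=f_r=0$, and $U$ by $f_1\cdots f_r\neq0$. The next comparison is of the type introduced by Katz \cite{katz}. We include a proof in order to fix the powers of $p$. Put $\mu_k=(k-1)!\,(-\pi)^{-k}$.

\begin{lemma}\label{laplace}
The rule
$$\prod_j\frac{\mu_{k_j}}{f_j^{k_j}}\;x^v\frac{dx}{x}\ \longmapsto\ t^kx^v\qquad(k_1,\dots,k_r\geq1)$$
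defines a horizontal map $\iota:H^n_{rig}(U)\to H_{rig}$ that commutes with Frobenius. If $Z$ is smooth of codimension $r$, then $\iota$ factors through the residue map onto $H^{n-r}_{rig}(Z)(-r)$.
\end{lemma}
\begin{proof}
Let $L$ be the reverse rule, from overconvergent series in $t,x^{\pm1}$ divisible by $t_1\cdots t_r$ to overconvergent functions on $U$. It is the substitution $t_j^k\mapsto\mu_ks_j^k$ followed by $s_j=1/f_j$. The first step is bijective on overconvergent series by Lemma \ref{growth}. It takes $(t_j\partial_{t_j}+\pi t_jf_j)t_j^k$ to $k\mu_k(1-f_js_j)s_j^k$. So $L$ is surjective, and its kernel consists of the twisted derivatives in the $t_j$. Since $\pi\mu_{k+1}=-k\mu_k$, it takes the twisted derivatives in $x$ and $\lambda$ to the ordinary ones. Hence $\iota$ is well defined and horizontal.

The coefficient of $D$ in Lemma \ref{key}, for $\alpha=0$ and $n=-pk$, gives $\sum_jA_j\mu_{pk+j}=\mu_k/p$. Consider one pair $t,f$ at a time and write $\sigma(f)=f^p+pg$. Its contribution to $\prod A(z_ix^{a_i})$ is $A(tf)e^{\pi pgt^p}$, and
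$$L\big(t^{pk}A(tf)e^{\pi pgt^p}\big)=\frac1p\sum_{i\geq0}\frac{(\pi pg)^i}{i!}\,\frac{\mu_{k+i}}{f^{p(k+i)}}=\frac{\mu_k}{p\,\sigma(f)^k}.$$
As $d=n+r$, we get $L\circ Fr=p^n\sigma\circ L$, which is the pullback on $n$-forms.

A form with no pole along $f_j$ is $L(\pi t_jf_jh)$ for some $h$ independent of $t_j$. The element $\pi t_jf_jh$ is a twisted derivative of $h$, so $\iota$ kills the form. By the Mayer-Vietoris and Gysin sequences, the quotient of $H^n_{rig}(U)$ by such forms is $H^{n+r}_{Z,rig}(\mathbb T)=H_{rig}^{n-r}(Z)(-r)$.
\end{proof}

So the Frobenius map of $Z$ corresponds to $p^{-r}Fr$. For $r>1$ our statements about $Z$ refer to the image of its cohomology under $\iota$. For $r=1$ we can name the kernel.

\begin{cor}\label{hyp}
Let $r=1$ and suppose that $p$ divides none of the $\vol(I)$. Then $Z$ is smooth, and the $\omega_b$ with $b\in\cB_0\setminus\{0\}$ form a basis of the primitive cohomology, i.e., of the cokernel of $H^{n-1}_{rig}(\mathbb T)\to H^{n-1}_{rig}(Z)$. In this basis the Frobenius matrix is regular at $\lambda=0$, and its value is given by \eqref{intro}.
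\end{cor}
\begin{proof}
At a singular point we would have $\sum a_iz_ix^{a_i}=0$ in characteristic $p$. The indices of the monomials $z_ix^{a_i}$ of least valuation form a member of $T$, and the corresponding $a_i$ would be dependent modulo $p$. This is excluded, so $Z$ is smooth.

The space $H^n_{rig}(U)$ is finite dimensional and separated, so it is spanned by algebraic forms. By the last part of Lemma \ref{reduce}, it is spanned by the $L(\omega_b)$ with $b\neq0$ and the $L(\partial_m1)$. The residues of the latter span the image of $H^{n-1}_{rig}(\mathbb T)$, and $\iota$ kills them. The $[b]$, $b\in\cB_0$, form a basis of $Q$, since their leading monomials do. So the $\omega_b$ are independent in $H_{rig}$ by Theorem \ref{basis}. Now apply Theorem \ref{main} with $d=n+1$.
\end{proof}

\begin{remark}
For $r=1$ and $n\geq2$, the interior monomials span the lowest weight part of the middle de Rham cohomology of the hypersurface \cite{bat}. This is the part that comes from a smooth compactification.
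\end{remark}

\subsection{Calabi-Yau complete intersections}
Let $\PP$ be a projective simplicial toric variety of dimension $n$, with primitive ray generators $v_1,\dots,v_s$ and toric divisors $D_1,\dots,D_s$. Let $I_1,\dots,I_r$ be a partition of $\{1,\dots,s\}$ such that each $E_j=\sum_{i\in I_j}D_i$ is nef and Cartier. Let $X$ be the intersection of general members of the systems $|E_j|$. We assume that $X$ is non-empty and misses the singular locus of $\PP$.\footnote{The latter is automatic when $\dim X\leq3$ and $\PP$ is a maximal crepant partial resolution as in \cite{bb}, since the singular locus then has codimension at least $4$.} Its mirror \cite{bb} is given by
$$f_j=1+\sum_{i\in I_j}z_ix^{v_i}=0\qquad(j=1,\dots,r).$$
We take $z_i=\epsilon_i\lambda^{w_i}$, where $\sum w_iD_i$ is any ample Cartier divisor. Thus $a_i=(e_j,v_i)$ for $i\in I_j$, and the constant terms give $a_{s+j}=(e_j,0)$ with $w_{s+j}=0$. The class $\omega=\pi^rt_1\cdots t_r$ corresponds, up to sign, to the holomorphic volume form.

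Let $H_{amb}(X)$ be the quotient of $H^*(\PP,\Q)$ by the annihilator of $E_1\cdots E_r$. The $p$-adic Gamma class of the tangent bundle of $X$ is
$$\Gamma_p(X)=\frac{\prod_{i\leq s}\Gamma_p(D_i)}{\prod_j\Gamma_p(E_j)}=\exp\Big(-\sum_{k=3,5,\dots}(k-1)!\,\zeta_p^*(k)\,\mathrm{ch}_k(X)\Big).$$

\begin{theorem}\label{cy}
Let $p$ be any prime. The space $H^\circ$, which contains $\omega$ and its derivatives, has dimension $\dim H_{amb}(X)$. Its fiber at $\lambda=0$ is $K\otimes H_{amb}(X)$, with $\omega$ corresponding to $1$ and $\delta$ to $\sum w_iD_i$. On this fiber the Frobenius map $p^{-r}Fr$ sends a class $h\in H_{amb}^{2j}(X)$ to
$$p^{\dim X-j}\,\Gamma_p(X)\,h.$$
\end{theorem}
\begin{proof}
Let $\psi_j$ be the piecewise linear function on the fan that equals $1$ at $v_i$ for $i\in I_j$ and $0$ at the other $v_i$. It is convex and integral, since $E_j$ is nef and Cartier. Put $J_0=\{s+1,\dots,s+r\}$. By ampleness, each maximal cone $I$ of the fan gives a member $I\cup J_0$ of $T$, whose linear form has strict inequalities at all other indices. The corresponding cones cover the set
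$$\{(y,v):y_j\geq\psi_j(v)\text{ for all }j\}.$$
This set is convex and contains every $a_i$, so it equals $C$. Hence $T$ is the triangulation with these maximal simplices. Its interior members are those that contain $J_0$.

Because $\psi_j$ is integral, every sector has $\alpha_{s+j}=0$. The linear relations give $D_{s+j}=-E_j$. It follows that $Q_\alpha=H^*(\PP_\alpha,\Q)$, where $\PP_\alpha$ is the orbit closure of the cone $\supp\alpha$, and that $Q_\alpha^\circ=E_1\cdots E_r\,Q_\alpha$.

If $\alpha\neq0$, this cone is not smooth, so $X$ misses $\PP_\alpha$. Then $\bigoplus\mathcal O(E_j)$ has a nowhere vanishing section on $\PP_\alpha$, and $Q^\circ_\alpha=0$. Therefore $Q^\circ=Q_0^\circ\subset Q^t$ whatever $p$ is, and Theorems \ref{basis} and \ref{main}(2) apply to $H^\circ$.

The class of $\omega$ at $\lambda=0$ is $(-1)^rE_1\cdots E_r$, and multiplication by it identifies $H_{amb}(X)$ with $Q^\circ$. By \eqref{loggamma}, $1/\Gamma_p(-D)=\Gamma_p(D)$ for nilpotent $D$. So the Gamma factor in $\Phi$ is $\Gamma_p(X)$. The power of $p$ is $p^{-r}p^{n+r}p^{-(r+j)}=p^{\dim X-j}$.
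\end{proof}

If $\dim X=3$, then $\Gamma_p(X)=1-\zeta_p^*(3)c_3(X)$. In a homogeneous basis containing $1$ and the class of a point, the matrix is diagonal except for the entry $-p^3\chi(X)\zeta_p^*(3)$. For $\PP=(\PP^1)^n$, $r=1$ and $z_i=\lambda$ we obtain $\Gamma_p(X)=e^{\Gamma_p'(0)\delta}/\Gamma_p(\delta)$. The hyperoctahedral constants of \cite{bv}, which describe the inverse of Frobenius, are the coefficients of the reciprocal series.

\subsection{The quintic}
For $\PP=\PP^4$ with hyperplane class $h$ and $z_i=\lambda$ we have $\delta=5h$ at $\lambda=0$. There Theorem \ref{cy} gives
$$p^{-1}Fr\,\omega=p^3\,\frac{\Gamma_p(\delta/5)^5}{\Gamma_p(\delta)}\,\omega=p^3\omega+p^3\,\frac{24}{5^2}\cdot\frac{\zeta_p^*(3)}{3}\,\delta^3\omega.$$
This is the result of \cite{sh1,sh2}, now including $p=2$ and $p=5$.

For $p\neq5$ we also get the full matrix of the pencil $\lambda\sum x_i^5+x_0\cdots x_4=0$, of which \cite{sh1} computes the invariant block. Take $M=\{(k,u)\in\Z\oplus\Z^5:|u|=5k\}$. There are five maximal simplices, each of volume $125$, and the interior monomials span the middle cohomology of the projective threefold. The sectors vanish on the monomial $x_0\cdots x_4$. On the other five monomials they are the vectors $\alpha\in\{0,\frac15,\dots,\frac45\}^5$ with $|\alpha|\in\Z$ and with $\nu\geq1$ entries equal to zero. The space $Q_\alpha^\circ$ has basis $h,\dots,h^{\nu-1}$, with $h^\nu=0$. There are $1$, $40$ and $120$ sectors with $\nu=5$, $3$ and $2$, and none with $\nu=4$. This accounts for $4+80+120=204$ dimensions, on which the Frobenius map is
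$$Q_\alpha^\circ\to Q^\circ_{\alpha'},\qquad h^j\mapsto\frac{(-1)^{|\alpha|}\,p^{\,4-|\alpha|-j}}{\Gamma_p(5h)\prod_{i=0}^4\Gamma_p(\alpha_i'-h)}\,h^j.$$

\end{document}
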